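\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm,mathtools}
\numberwithin{equation}{section}
\calclayout

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{question}[thm]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\LIP}{\mathrm{LIP}}
\newcommand{\Lip}{\mathrm{Lip}}
\newcommand{\Ch}{\mathrm{Ch}}
\newcommand{\dist}{\operatorname{dist}}
\DeclareMathOperator*{\LIM}{LIM}
\newcommand{\eps}{\varepsilon}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
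\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}

\title[Representation of local energies by Sobolev spaces]{Representation of Dirichlet forms and local energies by metric Sobolev spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We characterize the functionals that arise as Sobolev energies of compact metric measure spaces. For $1<p<\infty$, every densely defined, convex, $p$-homogeneous, local and lower semicontinuous energy on the continuous functions of a compact metrizable space is the Cheeger energy of a compatible metric and a finite measure. In particular, after a time change, every regular strongly local Dirichlet form is given by upper gradients, for a metric induced by an embedding in Hilbert space. If the state space is compact and the martingale dimension $k$ is finite, a time change of the form is isomorphic to the Cheeger energy of a measure on $\R^{3k+9}$.

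We also prove that $W^{1,p}(X)\otimes W^{1,p}(Y)$ is dense in the Beppo--Levi space $J^{1,p}(X,Y)$ whenever $1\le p<\infty$ and the two Sobolev spaces are separable. This answers a question of Eriksson-Bique, Rajala and Soultanis.
\end{abstract}

\maketitle

\section{Introduction}

There are two main approaches to first order calculus on non-smooth spaces. One starts from a metric and a measure, differentiates functions along curves, and arrives at the Sobolev space $W^{1,p}(X,d,\mu)$ and the \emph{Cheeger energy} $\int|Df|^p\,\ud\mu$, see \cite{AGS13,Che,HKST,Sha}. The other takes the energy itself as the basic object. It comprises Dirichlet forms \cite{BH,FOT}, axiomatic Sobolev spaces \cite{GT}, and the energies constructed on fractals as scaling limits \cite{BB,MS}. The second approach appears to be much more general. For instance, the Cheeger energy of the Sierpi\'nski carpet with its usual metric and measure vanishes identically, while the carpet carries a non-trivial self-similar $p$-energy for every $p>1$.

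Passing between the two theories has often been useful. Eriksson-Bique, Rajala and Soultanis \cite{ERS} proved the tensorization of $W^{1,2}$ for spaces whose Sobolev norm is equivalent to that of a Dirichlet form, by importing from Dirichlet form theory the density of algebraic tensor products. We consider the opposite direction, the \emph{representation problem}: which abstract energies are Cheeger energies of some metric and some measure?

For a Dirichlet form with a \emph{fixed} reference measure there are obstructions. The energy measures may be singular, and Sturm's examples \cite{Stu} show that even a uniformly elliptic form on a Euclidean domain can differ from the Cheeger energy of its intrinsic metric. Ambrosio--Gigli--Savar\'e \cite{AGS15} identified an additional condition, upper regularity, which characterizes equality of the two; see also Koskela--Zhou \cite{KZ}. If the measure may be changed, a representation is known for the Sierpi\'nski gasket through harmonic coordinates and the Kusuoka measure \cite{Kig,KZ}. For general forms, Hino \cite{Hin13a} constructed measurable Riemannian structures and Hinz--Kelleher--Teplyaev \cite{HKT} studied intrinsic metrics of energy dominant measures, but these results do not describe the energy by curves. We show that, once the measure is free, there is no obstruction at all, for any $p\in(1,\infty)$.

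\subsection{Local energies are Cheeger energies}

\begin{defn}\label{def:energy}
Let $X$ be a compact metrizable space and $p\in(1,\infty)$. Let $\cA\subset C(X)$ be a dense linear subspace which contains the constants and is closed under $\vee$ and $\wedge$. A map $\cE\colon\cA\to[0,\infty)$ is a \emph{local $p$-energy} if
\begin{itemize}
\item[(E1)] $\cE^{1/p}$ is a seminorm and $\cE(1)=0$;
\item[(E2)] $\cE(f\vee g)+\cE(f\wedge g)=\cE(f)+\cE(g)$ for $f,g\in\cA$;
\item[(E3)] $\cE$ is lower semicontinuous on $\cA$ under uniform convergence.
\end{itemize}
It is \emph{quadratic} if $p=2$ and $\cE$ satisfies the parallelogram law. We write $\overline\cE\colon C(X)\to[0,\infty]$ for the largest lower semicontinuous extension of $\cE$.
\end{defn}

The definition involves no metric, measure or gradient. The Cheeger energy of any compatible metric and finite measure is a local $p$-energy on $W^{1,p}\cap C(X)$. Our main result is that there are no others.

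\begin{thm}\label{thm:main}
Let $\cE$ be a local $p$-energy on $X$. Then there exist a metric $d$ inducing the topology of $X$ and a finite Borel measure $\mu$ such that a function $f\in C(X)$ belongs to $W^{1,p}(X,d,\mu)$ if and only if $\overline\cE(f)<\infty$, and in that case
\[
\overline\cE(f)=\int_X|Df|^p\,\ud\mu .
\]
If $\cE$ is quadratic, $(X,d)$ can be taken isometric to a subset of $\ell^2$.
\end{thm}

No Poincar\'e inequality, dimension bound, reflexivity or separability is assumed. The theorem applies, for example, to the self-similar $p$-energies on the Sierpi\'nski carpet \cite{MS}, which are therefore given by minimal weak upper gradients for every $p>1$.

Let now $(\cE,\cF)$ be a regular strongly local Dirichlet form on $L^2(X,m)$, with $X$ locally compact, separable and metrizable. Call a finite measure $\mu$ \emph{admissible} if $m\ll\mu$ and $\mu$ charges no set of zero capacity. Then $(\cE,\cF\cap C_c(X))$ is closable in $L^2(\mu)$, and its closure $\cE^\mu$ is the Dirichlet form of a time change of the associated diffusion \cite[Section 6.2]{FOT}.

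\begin{cor}\label{cor:dirichlet}
For every regular strongly local Dirichlet form there exist an admissible measure $\mu$ and a metric $d$, induced by a topological embedding of $X$ in $\ell^2$, such that
\[
\cF\cap C_c(X)=W^{1,2}(X,d,\mu)\cap C_c(X),
\]
and the energy measure of each $f$ in this space is $|Df|^2\mu$. If $X$ is compact, then $\cE^\mu$ is the Cheeger energy of $(X,d,\mu)$, with domain $W^{1,2}(X,d,\mu)$.
\end{cor}

For non-compact $X$ the Sobolev space is taken on the completion, which will be the one-point compactification. Energy measures are normalized to have mass $\cE(f,f)$.

\begin{remark}
The time change cannot be omitted, by the obstructions recalled above. If $m$ is finite and the form has a carr\'e du champ, it can be made arbitrarily small: $\mu=\theta m$ with $\theta\ge1$ and $\|\theta-1\|_{L^1(m)}<\eps$, cf. Theorem \ref{thm:gen}. In many cases one can also use a geodesic metric, cf. Remark \ref{rmk:geodesic}. The pair $(d,\mu)$ is not canonical, and we do not claim that it is doubling or supports a Poincar\'e inequality. In particular we do not address the attainment problem of \cite{KM}.
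\end{remark}

The proof of Theorem \ref{thm:main} has three steps. We first construct energy measures from (E1)--(E3). We then build an embedding of $X$ one coordinate at a time, using small corrugations in the spirit of Nash \cite{Nash}. As in Alberti's Lusin type theorem \cite{Alb}, each corrugation is controlled only outside a small exceptional set, and we absorb the error by increasing the measure on that set. Finally, a lattice argument shows that the resulting Cheeger energy is not smaller than $\overline\cE$.

\subsection{Euclidean models for forms of finite index}

The \emph{index} of a strongly local Dirichlet form is the least $k$ such that, for all $f_1,\dots,f_M\in\cF$, the matrix of densities of the mutual energy measures $\Gamma(f_i,f_j)$, with respect to a dominating measure, has rank at most $k$ almost everywhere. Hino \cite{Hin10} proved that it equals the martingale dimension of the diffusion. The Cheeger energy of a measure on $\R^N$ has index at most $N$. The converse is an analogue of the Nash embedding theorem.

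\begin{thm}\label{thm:nash}
Let $(\cE,\cF)$ be a regular strongly local Dirichlet form of index $k<\infty$ on a compact space $X$, and let $N=3k+9$. Then there exist an admissible measure $\mu$ and a bounded Borel map $F\colon X\to\R^N$ such that $\phi\mapsto\phi\circ F$ is an isometry of $L^2(F_\#\mu)$ onto $L^2(\mu)$ which identifies the Cheeger energy of $(\R^N,|\cdot|,F_\#\mu)$ with $\cE^\mu$, domains included.
\end{thm}

The index is finite for Brownian motion on generalized Sierpi\'nski carpets \cite{Hin13b} and, more generally, under sub-Gaussian heat kernel estimates \cite{EM}. It is also finite for the forms constructed in \cite[Proposition 3.6]{ERS} on spaces of finite Hausdorff dimension. On compact spaces all of these are thus time changes of Euclidean Sobolev energies, with a possibly singular measure.

In general $F$ cannot be a topological embedding, since the Hilbert cube carries forms of index one.

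\begin{question}
If $X$ has finite topological dimension, does Theorem \ref{thm:nash} hold, for some $N$, with a topological embedding $F$?
\end{question}

\subsection{Density of the algebraic tensor product}

Let $(X,d_X,\mu)$ and $(Y,d_Y,\nu)$ be metric measure spaces, and write $f^y=f(\cdot,y)$ and $f_x=f(x,\cdot)$. The Beppo--Levi space $J^{1,p}(X,Y)$ consists of the $f\in L^p(X\times Y)$ almost all of whose slices are Sobolev, with
\begin{equation}\label{eq:J}
\int_Y\|f^y\|_{W^{1,p}(X)}^p\,\ud\nu(y)+\int_X\|f_x\|_{W^{1,p}(Y)}^p\,\ud\mu(x)<\infty .
\end{equation}
The $p$-th root of \eqref{eq:J} is equivalent to the norm used in \cite{ERS}. The fact about Dirichlet forms needed there, the density of finite sums $\sum_ju_j(x)v_j(y)$, is a Hilbert space theorem \cite[Chapter V]{BH}. It is asked in \cite[Question 1.7]{ERS} whether the same holds for all separable Sobolev spaces. It does, and the lattice identity (E2) can replace the inner product.

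\begin{thm}\label{thm:tensor}
Let $p\in[1,\infty)$, and suppose that $W^{1,p}(X)$ and $W^{1,p}(Y)$ are separable. Then $W^{1,p}(X)\otimes W^{1,p}(Y)$ is norm dense in $J^{1,p}(X,Y)$.
\end{thm}

Separability of one factor is not enough, cf. Remark \ref{rmk:nonsep}. The proof of Theorem \ref{thm:tensor}, in Section \ref{sec:tensor}, is independent of Sections \ref{sec:measures}--\ref{sec:nash}.

\subsection{Notation and conventions}

Metric measure spaces are complete and separable, with Borel measures that are finite on bounded sets. We denote by $W^{1,p}$ the Banach space of a.e.-classes of Newton--Sobolev functions, and by $|Df|$ the minimal $p$-weak upper gradient. We use the standard calculus rules from \cite{HKST}, in particular \emph{locality}: $|Df|=|Dg|$ a.e. on $\{f=g\}$. We set $\Ch(f)=\int|Df|^p\,\ud\mu$ for $f\in W^{1,p}$, and $\Ch(f)=\infty$ for other $f\in L^p$.

The asymptotic Lipschitz constant $\Lip_au(x)=\lim_{r\to0}\Lip(u|_{B(x,r)})$ is upper semicontinuous. If $p>1$ and $\mu$ is finite, then by density in energy \cite{AGS13}
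\begin{equation}\label{eq:relax}
\Ch(f)=\inf\Big\{\liminf_{n\to\infty}\int(\Lip_au_n)^p\,\ud\mu:\ u_n\in\LIP_b,\ u_n\to f\text{ in }L^p(\mu)\Big\}.
\end{equation}
In particular $\Ch$ is lower semicontinuous in $L^p$. A bound $|Df_n|\le g$ with $g\in L^p$ also passes to $L^p$-limits.

For a bounded Borel function $f$ and $r>0$ we define the \emph{folded function}
\[
S_rf=\dist(f,r\Z).
\]
Then $0\le S_rf\le r$, and the space is a finite union of Borel sets on each of which $S_rf=\pm f+\text{const}$.

\section{Energy measures}\label{sec:measures}

In this section $\cE$ is a local $p$-energy, and $\cA^+$ is the set of non-negative functions in $\cA$. Since $\cA$ is a dense lattice, for $K\subset U$ with $K$ compact and $U$ open there is $\chi\in\cA^+$ equal to $1$ on $K$ and supported in $U$. Hence every compact set is a decreasing intersection of sets $\{\chi_n>0\}$ with $\chi_n\in\cA^+$.

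The idea of localizing a $p$-energy by folding is used by Sasaya \cite{Sas}, under a different set of axioms which includes Clarkson's inequalities. We give a complete proof under (E1)--(E3).

\begin{prop}\label{prop:measures}
There is a unique family of finite Borel measures $(\Gamma_f)_{f\in\cA}$ such that
\begin{itemize}
\item[(i)] $\Gamma_f(X)=\cE(f)$, and $\Gamma_{af+b}=|a|^p\Gamma_f$ for $a,b\in\R$;
\item[(ii)] $\Gamma_f$ and $\Gamma_g$ have the same restriction to $\{f=g\}$.
\end{itemize}
Moreover,
\begin{itemize}
\item[(iii)] $f\mapsto\Gamma_f(B)^{1/p}$ is a seminorm for every Borel set $B$, and it satisfies the parallelogram law if $\cE$ is quadratic.
\end{itemize}
\end{prop}

\begin{proof}
\emph{Construction.} By (E2) applied to $f$ and $-f$ we have $\cE(|f|)=\cE(f)$. On a bounded interval, $\dist(\cdot,r\Z)$ is a finite composition of maps $t\mapsto c'\pm|t-c|$. Thus $S_rf\in\cA$ and $\cE(S_rf)=\cE(f)$. Also $\cE(f\wedge g)\le\cE(f)+\cE(g)$, and for $\chi\in\cA^+$ the axioms (E2) and (E3) give
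\begin{equation}\label{eq:small}
\cE(\chi\wedge r)=\cE(\chi)-\cE(\chi\vee r)\longrightarrow0\quad\text{as }r\to0 .
\end{equation}
Fix a positive linear functional $\LIM_{r\to0}$ on the bounded functions on $(0,\infty)$ which extends the limit at $0$ and is invariant under dilations. It exists by the Markov--Kakutani theorem. For $\chi\in\cA^+$ put
\[
\alpha_f(\chi)=\LIM_{r\to0}\int_0^1\cE\big(S_r(f+rt)\wedge\chi\big)\,\ud t .
\]
The integrand is lower semicontinuous and $1$-periodic in $t$, and is at most $\cE(f)+\cE(\chi)$. We have $\alpha_f(0)=0$, $\alpha_f(\chi)=\cE(f)$ if $\chi>0$ on $X$, and by (E2)
\begin{equation}\label{eq:val}
\alpha_f(\chi\vee\psi)+\alpha_f(\chi\wedge\psi)=\alpha_f(\chi)+\alpha_f(\psi).
\end{equation}
If $\chi\le\psi$ and $u\le r$, then $u\wedge\chi=(u\wedge\psi)\wedge(\chi\wedge r)$. So $\alpha_f$ is monotone, by \eqref{eq:small}. For compact $K$ define
\[
\Gamma_f(K)=\inf\{\alpha_f(\chi):\ \chi\in\cA^+,\ \chi>0\text{ on }K\}.
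\]
By monotonicity we may restrict the infimum to functions supported in a given neighbourhood of $K$. Together with \eqref{eq:val}, this shows that $\Gamma_f$ is monotone, subadditive, and additive on disjoint compact sets. Moreover $\Gamma_f(K)$ is the infimum of $\Gamma_f$ over the compact neighbourhoods of $K$. Thus $\Gamma_f$ is a regular content and extends to a Borel measure \cite[\S\S53--54]{Hal}, of mass $\cE(f)$.

The average in $t$ gives $\alpha_{\pm f+b}=\alpha_f$, and dilation invariance gives $\alpha_{af}(a\chi)=a^p\alpha_f(\chi)$ for $a>0$. This proves (i). By construction, $\Gamma_f=\Gamma_g$ on every \emph{open} set on which $f=g$.

\emph{Proof of (ii).} Suppose first that $f\ge g$, and let $B=\{f=g\}$. For all but countably many $t>0$ the set $\{f=g+t\}$ is null for $\Gamma_f+\Gamma_g$. For such $t$ put $u_t=f\vee(g+t)$ and $v_t=f\wedge(g+t)$. The pair $(\Gamma_{u_t},\Gamma_{v_t})$ equals $(\Gamma_f,\Gamma_g)$ on $\{f>g+t\}$ and $(\Gamma_g,\Gamma_f)$ on $\{f<g+t\}$. By (E2) no mass is left for $\{f=g+t\}$. Therefore, as $t\to0$,
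\[
\cE(u_t)\to\Gamma_f(X\setminus B)+\Gamma_g(B),\qquad \cE(v_t)\to\Gamma_g(X\setminus B)+\Gamma_f(B).
\]
Since $u_t\to f$ and $v_t\to g$ uniformly, (E3) gives $\Gamma_f(B)=\Gamma_g(B)$.

For general $f,g$ and $\chi\in\cA^+$, apply this to the pairs $(h,f)$ and $(h,g)$, where $h=(f\vee g)+|f-g|+\chi$. We find that $\Gamma_f$ and $\Gamma_g$ give the same mass to $\{f=g\}\cap\{\chi=0\}$. The sets $\{\chi=0\}$ form a $\pi$-system which contains $X$ and generates the Borel sets, so (ii) follows.

\emph{Uniqueness.} Any family satisfying (i) and (ii) has $\Gamma_{S_rf}=\Gamma_f$. The measure $\Gamma_{S_rf\wedge\chi}$ then equals $\Gamma_f$ on $\{\chi>r\}$, vanishes on $\{\chi=0\}$, and is at most $\Gamma_f+\Gamma_\chi$ on $\{0<\chi\le r\}$. Hence $\Gamma_f(\{\chi>0\})=\lim_{r\to0}\cE(S_rf\wedge\chi)$, which determines $\Gamma_f$.

\emph{Proof of (iii).} Fix $h\in\cA$ and consider the signed measures $G_f=\Gamma_{h+f}+\Gamma_{h-f}-2\Gamma_h$. We have $G_0=0$, and $G_f=G_g$ on any set where $f=\pm g+\text{const}$. As in the previous paragraph,
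\[
G_f(\{\chi>0\})=\lim_{r\to0}G_{S_rf\wedge\chi}(X),
\]
and the right side is non-negative because $\cE$ is convex. Thus $G_f\ge0$. It follows that $f\mapsto\Gamma_f(B)$ is midpoint convex. Being bounded by $\cE$, it is convex, and by homogeneity its $p$-th root is a seminorm. If $\cE$ is quadratic, the same argument applies to the measures $G_f-2\Gamma_f$, which have total mass zero, and shows that they vanish.
\end{proof}

\section{Construction of the metric and the measure}\label{sec:metric}

In this section we prove Theorem \ref{thm:main} and Corollary \ref{cor:dirichlet}. Let $Z=c_0$; if $\cE$ is quadratic we may instead take $Z=\ell^2$. We regard $\R^N$ as the span of the first $N$ unit vectors of $Z$, and write $|\cdot|_*$ for the dual norm, that is, the $\ell^1$- or $\ell^2$-norm.

We consider pairs $(F,\mu)$ consisting of a bounded Borel map $F\colon X\to Z$ and a finite measure on $X$. The distance between two pairs is $\sup_X\|F-F'\|+|\mu-\mu'|(X)$.

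\begin{defn}
The pair $(F,\mu)$ is \emph{short} if the coordinates of $F$ belong to $\cA$ and $\Gamma_{y\cdot F}\le|y|_*^p\,\mu$ for all finitely supported $y$. It \emph{$\delta$-resolves} $f\in\cA$ if there is $\phi\in\LIP_b(Z)$ with
\[
\|\phi\circ F-f\|_{L^p(\mu)}<\delta,\qquad\int_X(\Lip_a\phi)^p\circ F\,\ud\mu<\cE(f)+\delta .
\]
\end{defn}

Since $\Lip_a\phi$ is bounded and upper semicontinuous, the pairs which $\delta$-resolve $f$ form an open set. If $F$ takes values in $\R^N$, it is equivalent to use $\phi\in\LIP_b(\R^N)$. Shortness will give $\overline\cE\le\Ch$, and resolving sufficiently many functions will give $\Ch\le\overline\cE$. The following proposition, which is the key step, reconciles the two requirements.

\begin{prop}\label{prop:step}
Let $(F,\mu)$ be short, with $F\in\cA^N$, and let $f\in\cA$ and $\eps,\delta>0$. Then there exist $\eta>0$, $g\in\cA$ and a measure $\mu'$, with $\mu\le\mu'\ll\mu+\Gamma_f+\Gamma_g$, such that the pair $\big((F,\eta f,g),\mu'\big)$ is short, $\delta$-resolves $f$, and is within distance $\eps$ of $(F,\mu)$.
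\end{prop}

We need some linear algebra. Let $\mathcal Q$ be the set of seminorms $q\le|\cdot|_*$ on $\R^N$, required to satisfy the parallelogram law if $Z=\ell^2$. It is compact under locally uniform convergence.

\begin{lemma}\label{lem:linear}
Let $q\in\mathcal Q$, $v\in\R^N$ and $\kappa>0$. There exist $a,c\in\R^N$ and $b\in\R$ with $v=a+bc$ and
\begin{equation}\label{eq:linear}
|(a,b)|_*^p<q(v)^p+\kappa,\qquad\max_{|(y,t)|_*=1}q(y+tc)^p<1+\kappa .
\end{equation}
\end{lemma}

\begin{proof}
If $Z=c_0$, take $a=0$, $b$ slightly larger than $q(v)$, and $c=v/b$.

If $Z=\ell^2$, write $q(y)=|A_0y|$ with $A_0$ symmetric and $0\le A_0\le I$. Raising the zero eigenvalues of $A_0$ slightly, we get an invertible $A$ with $0\le A\le I$, $q\le|A\,\cdot|$ and $|Av|^2<q(v)^2+\kappa$. Let $B=(I-A^2)^{1/2}$, write $BAv=be$ with $|e|=1$, and put $a=A^2v$ and $c=A^{-1}Be$. Then $a+bc=v$ and $|a|^2+b^2=|Av|^2$. Finally
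\[
q(y+tc)\le|Ay+B(te)|\le|(y,t)|,
\]
because $(y,z)\mapsto Ay+Bz$ is the adjoint of an isometry.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:step}]
Given $\kappa>0$, let $C_\kappa$ be such that $(s+t)^p\le(1+\kappa)s^p+C_\kappa t^p$ for $s,t\ge0$. By Proposition \ref{prop:measures}(iii), the map $(F,\eta f)$ and the measure $(1+\kappa)\mu+C_\kappa\eta^p\Gamma_f$ form a short pair. It is as close to $(F,\mu)$ as we wish if first $\kappa$ and then $\eta$ is small. Renaming this pair, we may assume that $f=v\cdot F$ for some $v\in\R^N$. It remains to add the coordinate $g$.

There is a Borel map $x\mapsto q_x\in\mathcal Q$ such that $\ud\Gamma_{y\cdot F}=q_x(y)^p\,\ud\mu(x)$ for all $y\in\R^N$. Indeed, for rational $y$ we take Radon--Nikodym derivatives, which inherit homogeneity, convexity and the parallelogram law outside one null set, and we extend by continuity.

Fix a new $\kappa>0$. The conditions \eqref{eq:linear} are open in $q$. By compactness of $\mathcal Q$, there are a finite Borel partition $(B_i)$ of $X$ and triples $(a_i,b_i,c_i)$, with $v=a_i+b_ic_i$, which satisfy \eqref{eq:linear} for $q=q_x$ whenever $x\in B_i$. Put $h_i=c_i\cdot F$ and $L=\max_i|c_i|_*$. Choose compact sets $K_i\subset B_i$, with union $K$, and functions $\chi_i\in\cA^+$ with disjoint supports and $\chi_i=1$ on $K_i$. For $r\in(0,1)$ define
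\[
g=\sum_i(S_rh_i)\wedge\chi_i,\qquad F'=(F,g),\qquad\mu'=(1+\kappa)\mu+2^p(\mu+\Gamma_g)|_{X\setminus K}.
\]
Then $0\le g\le r$, and by Proposition \ref{prop:measures}(ii)
\[
\Gamma_g(X\setminus K)\le L^p\mu(X\setminus K)+\sum_i\Gamma_{\chi_i}(\{0<\chi_i\le r\}).
\]
Thus $\sup g$ and $\mu'(X)-\mu(K)$ can be made arbitrarily small by choosing first $\kappa$, then the sets $K_i$, and finally $r$. In particular $(F',\mu')$ is close to $(F,\mu)$.

Each $K_i$ is a finite union of Borel pieces on which $g=\pm h_i+\text{const}$. On such a piece
\[
\Gamma_{y\cdot F+tg}=\Gamma_{(y\pm tc_i)\cdot F}\le(1+\kappa)|(y,t)|_*^p\,\mu,
\]
by \eqref{eq:linear}. On $X\setminus K$ we have $\Gamma_{y\cdot F+tg}\le2^p|(y,t)|_*^p(\mu+\Gamma_g)$. Hence $(F',\mu')$ is short.

Consider the linear function $\ell(z)=(v,0)\cdot z$ on the metric measure space $(\R^{N+1},\|\cdot\|_Z,F'_\#\mu')$. It satisfies $\ell\circ F'=f$ and $|D\ell|\le|v|_*$. On each of the above pieces of $K_i$,
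\[
f=a_i\cdot F+b_ih_i=(a_i,\pm b_i)\cdot F'+\text{const}.
\]
So $F'$ maps this piece into a closed set on which $\ell$ agrees with an affine function of Lipschitz constant $|(a_i,b_i)|_*$. By locality, $|D\ell|^p(F'(x))\le q_x(v)^p+\kappa$ for $\mu'$-a.e. $x\in K$. Consequently
\[
\Ch(\ell)\le\int_K(q_x(v)^p+\kappa)\,\ud\mu+|v|_*^p\big(\mu'(X)-\mu(K)\big)<\cE(f)+\delta
\]
for suitable choices of the parameters. By \eqref{eq:relax}, the pair $(F',\mu')$ $\delta$-resolves $f$.
\end{proof}

\begin{remark}\label{rmk:borel}
The proof did not use the continuity of $F$ or $f$. It applies to any vector lattice $\cA$ of bounded Borel functions which contains the constants and a dense subset of $C(X)$, and which carries measures $\Gamma_f$ satisfying (i)--(iii) of Proposition \ref{prop:measures}.
\end{remark}

For the opposite inequality, define the intrinsic distance of a finite measure $\mu$ by
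\[
d_\mu(x,x')=\sup\{v(x)-v(x'):\ v\in\cA,\ \Gamma_v\le\mu\}.
\]
For Dirichlet forms, comparisons of the following kind are well known, cf. \cite{AGS15,KZ}.

\begin{lemma}\label{lem:lower}
Let $d\le d_\mu$ be a metric inducing the topology of $X$. Then the Cheeger energy of $(X,d,\mu)$ satisfies $\overline\cE\le\Ch$ on $C(X)$.
\end{lemma}

\begin{proof}
The set $\{v\in\cA:\Gamma_v\le L^p\mu\}$ is a lattice. Since $d\le d_\mu$, its elements approximate a given $L$-Lipschitz function at any two points. By the lattice version of the Stone--Weierstrass theorem, they approximate it uniformly.

We next show that every Lipschitz function $u$ satisfies
\begin{equation}\label{eq:lipbound}
\overline\cE(u)\le\int_X(\Lip_au)^p\,\ud\mu .
\end{equation}
Let $G>\Lip_au$ be continuous. Cover $X$ by finitely many compact sets $C_j$ with open neighbourhoods $U_j$ such that $u|_{U_j}$ is $L_j$-Lipschitz and $L_j\le G$ on $U_j$. Let $u_j$ be an $L_j$-Lipschitz extension of $u|_{U_j}$ to $X$. Choose $\psi_j\in\cA^+$ with $\psi_j=0$ on $C_j$ and $u_j+\psi_j>u+2$ outside $U_j$. Given $r\in(0,1)$, take $v_j\in\cA$ with $|v_j-u_j|<r$ and $\Gamma_{v_j}\le L_j^p\mu$, and put $v=\min_j(v_j+\psi_j)$.

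Then $v<u+r$. A point at which the index $j$ attains the minimum therefore lies in $U_j\cap\{\psi_j<2r\}$. It follows that $|v-u|<r$ and, by Proposition \ref{prop:measures},
\[
\cE(v)\le\int_XG^p\,\ud\mu+2^p\sum_j(L_j^p\mu+\Gamma_{\psi_j})(\{0<\psi_j<2r\}).
\]
Letting $r\to0$, and then letting $G$ decrease to $\Lip_au$, we obtain \eqref{eq:lipbound}.

Now let $f\in C(X)$. By \eqref{eq:relax} and \eqref{eq:lipbound} there are $v_n\in\cA$ with $v_n\to f$ in $L^p(\mu)$ and $\limsup_n\cE(v_n)\le\Ch(f)$. Given $\eps>0$, the first paragraph provides $h\in\cA$ with $|h-f|<\eps/2$ and $\Gamma_h\ll\mu$. The functions $w_n=(v_n\vee(h-\eps))\wedge(h+\eps)$ satisfy $|w_n-f|<2\eps$ and
\[
\cE(w_n)\le\cE(v_n)+\Gamma_h(\{|v_n-f|>\eps/2\}).
\]
The last term tends to zero. As $\eps$ is arbitrary, $\overline\cE(f)\le\Ch(f)$.
\end{proof}

Theorem \ref{thm:main} is contained in the following more precise statement.

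\begin{thm}\label{thm:gen}
Let $\cE$ be a local $p$-energy, $\mu_0$ a finite Borel measure on $X$, and $\eps>0$. There exist a topological embedding $F\colon X\to Z$ and a measure $\mu\ge\mu_0$ with $(\mu-\mu_0)(X)<\eps$ such that, for the metric $d(x,x')=\|F(x)-F(x')\|$,
\[
\Ch=\overline\cE\ \text{ on }C(X),\qquad\Gamma_f=|Df|^p\mu\ \text{ for }f\in\cA .
\]
Every Borel set which is null for $\mu_0$ and for all $\Gamma_f$ is $\mu$-null.
\end{thm}

\begin{proof}
Since $C(X)\times\R$ is separable, there is a countable set $\cD\subset\cA$ such that $\{(f,\cE(f)):f\in\cD\}$ is dense in the graph of $\cE$. Let $(f_n)$ list each element of $\cD$ infinitely often.

Starting from the short pair $(0,\mu_0)$, Proposition \ref{prop:step} gives short pairs $(F_n,\mu_n)$ which $\frac1n$-resolve $f_n$, each within a distance $\eps_n$ of the preceding one. By openness, there is $\rho_n>0$ such that every pair within distance $\rho_n$ of $(F_n,\mu_n)$ also $\frac1n$-resolves $f_n$. We choose $\eps_n<2^{-n}\min\{\eps,\rho_1,\dots,\rho_{n-1}\}$. Then the pairs converge to a pair $(F,\mu)$ which $\frac1n$-resolves $f_n$ for every $n$, and $\mu$ has the stated size and null sets.

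The limit is short, because coordinates are never modified and $\mu_n\le\mu$. The map $F$ is continuous. It is injective, since its coordinates include a non-zero multiple of each element of $\cD$. Thus $d$ induces the topology of $X$. Shortness gives $d\le d_\mu$, so $\overline\cE\le\Ch$ by Lemma \ref{lem:lower}.

Since $\Lip_a(\phi\circ F)\le(\Lip_a\phi)\circ F$, formula \eqref{eq:relax} gives $\Ch\le\cE$ on $\cD$. By the choice of $\cD$ and the lower semicontinuity of $\Ch$, we get $\Ch\le\overline\cE$ on $C(X)$. Finally, the measures $|Df|^p\mu$ satisfy (i) and (ii) of Proposition \ref{prop:measures}, so they equal $\Gamma_f$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:dirichlet}]
Let $\widehat X$ be $X$ if $X$ is compact, and its one-point compactification otherwise. Put $\cC=\cF\cap C_c(X)$, $\cA=\cC+\R\subset C(\widehat X)$, and $\cE(f+c)=\cE(f,f)$ for $f\in\cC$. Then $\cA$ is a dense vector lattice and (E1) holds. The usual energy measures of a strongly local form satisfy (i) and (ii) of Proposition \ref{prop:measures}, see \cite{BH,FOT}, and this implies (E2).

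Suppose that $f_n+c_n\to f\in C_c(X)$ uniformly, with $f_n\in\cC$ of bounded energy. We may assume $c_n=0$: in the compact case constants belong to $\cC$, and otherwise $c_n\to0$. Let $\eps_n=\sup|f_n-f|$. The functions $(f_n-\eps_n)^+-(f_n+\eps_n)^-$ have energy at most $\cE(f_n)$, vanish outside the support of $f$, and converge to $f$ in $L^2(m)$. Since the form is closed, $f\in\cC$ and $\cE(f)\le\liminf_n\cE(f_n)$. This proves (E3), and also that $\cC=\{f\in C_c(X):\overline\cE(f)<\infty\}$.

Apply Theorem \ref{thm:gen} with $Z=\ell^2$ and a finite measure $\mu_0$ equivalent to $m$. Energy measures charge neither sets of zero capacity nor $\widehat X\setminus X$, so $\mu$ is admissible. This proves the first assertion. The parallelogram law passes from $\cE$ to $\overline\cE$, and by \eqref{eq:relax} to $\Ch$ on $L^2(\mu)$. Thus $W^{1,2}$ is a Hilbert space, and density in energy implies that Lipschitz functions are dense in norm. For compact $X$ they belong to $\cC$, which gives the last assertion.
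\end{proof}

\begin{remark}\label{rmk:geodesic}
Suppose that $X$ is connected and $\{\cE\le1\}$ is equicontinuous, as for Brownian motion on the standard planar carpet. Then the first assertion of Theorem \ref{thm:main} holds with a geodesic metric. To see this, take $(d,\mu)$ from Theorem \ref{thm:gen} and enlarge $\cA$ to $W^{1,p}\cap C(X)$. The assumptions make $d_\mu\ge d$ finite and continuous, so it induces the topology. Enlarging the metric does not increase $\Ch$, and hence $(d_\mu,\mu)$ represents $\overline\cE$ by Lemma \ref{lem:lower}. If two open $d_\mu$-balls $B(x,r)$ and $B(x',r')$ are disjoint, testing the definition of $d_\mu$ with $(r-d_\mu(x,\cdot))^+-(r'-d_\mu(x',\cdot))^+$ gives $r+r'\le d_\mu(x,x')$. Thus $d_\mu$ has approximate midpoints, and by compactness it is geodesic.
\end{remark}

\section{Dirichlet forms of finite index}\label{sec:nash}

In this section we prove Theorem \ref{thm:nash}. After the time change given by Corollary \ref{cor:dirichlet}, we may assume that $\cE$ is the Cheeger energy of a compact space $(X,d,m)$ and that $W=W^{1,2}(X,d,m)$ is a Hilbert space. Let $\cA$ now consist of all bounded Borel functions in $W$, with $\Gamma_f=|Df|^2m$. All measures below are absolutely continuous with respect to $m$, so uniform estimates and restrictions on the values of maps are understood $m$-a.e.

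For $G\in\cA^M$, let $\|DG\|^2$ be the largest eigenvalue of the matrix $(\ud\Gamma(G_i,G_j)/\ud m)_{i,j}$. This matrix has rank at most $k$ a.e.; for continuous $G$ this is the hypothesis, and in general it follows by density. The pair $(G,\theta m)$ is short, for $Z=\ell^2$, exactly when $\|DG\|^2\le\theta$. For Lipschitz $\phi$ we have the chain rule
\begin{equation}\label{eq:chain}
|D(\phi\circ G)|\le(\Lip_a\phi\circ G)\,\|DG\| .
\end{equation}

Each use of Proposition \ref{prop:step} adds two coordinates. To remove them, we push the map into a polyhedron of bounded dimension and then fold the polyhedron back into $\R^N$. The second part of the next proof is a Federer--Fleming type projection.

\begin{lemma}\label{lem:poly}
Let $M\ge k+3$. Every $G\in\cA^M$ is a limit, uniformly and in $W^M$, of maps in $\cA^M$ each of which takes values in a finite union of affine subspaces of dimension $k+3$.
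\end{lemma}

\begin{proof}
Fix $\lambda\in(0,1/4)$. Constants $C$ depend only on $M$ and $\int\|DG\|^2\,\ud m$.

\emph{Step 1: flattening on most of $X$.} By the rank condition and compactness of the set of orthonormal frames, there are a finite Borel partition $(B_i)$ and orthonormal systems $(e_{ij})_{j\le M-k}$ with $|D(e_{ij}\cdot G)|\le\lambda^2\|DG\|$ a.e. on $B_i$. Choose compact sets $K_i\subset B_i$, with union $K$, such that $\int_{X\setminus K}\|DG\|^2\,\ud m\le\lambda^4$. Take Lipschitz functions $\chi_i,\chi_i'\colon X\to[0,1]$ such that $\chi_i'=1$ on $K_i$, $\chi_i=1$ on the support of $\chi_i'$, and the $\chi_i$ have disjoint supports.

Let $\omega$ be the $1$-periodic function with $\omega(s)=\min\{1,s/\lambda\}-s$ on $[0,1]$. It is $\lambda^{-1}$-Lipschitz, $|\omega|\le1$, and $s+\omega(s)\in\Z$ unless $s\in(0,\lambda)+\Z$. For $r>0$ and $t\in[0,1]$ put
\[
w_{ij}=\frac{e_{ij}\cdot G}{r}+t,\qquad H=G+r\sum_{i,j}\chi_i\,\omega(w_{ij})\,e_{ij}.
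\]
Then
\[
\|D(H-G)\|\le C\Big(\lambda1_K\|DG\|+\lambda^{-1}1_{X\setminus K}\|DG\|+r\sum_i|D\chi_i|\Big).
\]
Fix $r$ so small that $|H-G|\le C\lambda$ and $\int\|D(H-G)\|^2\,\ud m\le C\lambda^2$ for all $t$.

Let $\beta\colon\R\to[0,1]$ be Lipschitz and $1$-periodic, equal to $0$ on $[0,\lambda]$ and to $1$ on $[2\lambda,1-\lambda]$. Set $\psi=\sum_i\chi_i'\prod_j\beta(w_{ij})\in\cA$. At a point where $\psi>0$ there is an $i$ such that $e_{ij}\cdot H\in r(\Z-t)$ for all $j$. Thus $H$ maps $\{\psi>0\}$ into finitely many affine $k$-planes. For each $x\in K$, the set of $t$ for which $\psi(x)<1$ has length at most $3M\lambda$. By Fubini's theorem we can fix $t$ so that $\int_{\{\psi<1\}}\|DG\|^2\,\ud m\le C\lambda$, and hence
\begin{equation}\label{eq:bad}
\int_{\{\psi<1\}}\|DH\|^2\,\ud m\le C\lambda .
\end{equation}

\emph{Step 2: projecting the remainder to a $2$-skeleton.} For $y\in\R^M$ let $c_j$ be a point of $\Z+\frac12$ nearest to $y_j$, and let $\tau(y)$ be the third smallest of the numbers $|y_j-c_j|$. On $\{\tau>0\}$ define
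\[
R(y)_j=c_j+\frac{y_j-c_j}{2\max\{|y_j-c_j|,\tau(y)\}} .
\]
This does not depend on the choice of $c_j$. We have $|R(y)-y|\le C$, and at most two coordinates of $R(y)$ are not integers. Replacing $\tau$ by $\max\{\tau,1/n\}$, $n\ge2$, gives Lipschitz maps which converge to $R$ on $\{\tau>0\}$, stay within a bounded distance of the identity, and have asymptotic Lipschitz constants at most $C/\tau$. The function $\tau$ is periodic, and $\tau^{-2}$ is integrable on $[0,1]^M$, since $\{\tau<s\}$ has measure at most $Cs^3$ there.

Let $\rho>0$, and write $\tau_z=\tau(H/\rho+z)$. By Fubini's theorem and \eqref{eq:bad} there is $z\in[0,1]^M$ such that
\[
\int_X\tau_z^{-2}(1+\|DH\|^2)\,\ud m<\infty,\qquad\int_{\{\psi<1\}}\tau_z^{-2}\|DH\|^2\,\ud m\le C\lambda .
\]
By \eqref{eq:chain} and the approximation just described, $H_\rho=\rho R(H/\rho+z)-\rho z$ belongs to $\cA^M$ and $\|DH_\rho\|\le C\tau_z^{-1}\|DH\|$. It takes values in finitely many affine $2$-planes, and $|H_\rho-H|\le C\rho$. Define $\widehat G=\psi H+(1-\psi)H_\rho$. Then
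\[
\|D(\widehat G-H)\|\le1_{\{\psi<1\}}\big(\|DH\|+\|DH_\rho\|\big)+C\rho|D\psi| .
\]
For small $\rho$ we obtain $|\widehat G-G|\le C\lambda$ and $\int\|D(\widehat G-G)\|^2\,\ud m\le C\lambda$. Every value of $\widehat G$ lies in the affine hull of one of the $k$-planes and one of the $2$-planes, and such a hull has dimension at most $k+3$.
\end{proof}

We use the following theorem of Minemyer \cite{Min}. \emph{Let $P\subset\R^M$ be a compact connected polyhedron of dimension $n$. Every $1$-Lipschitz map $P\to\R^{3n}$ is a uniform limit of piecewise linear embeddings which are isometric on each simplex of some triangulation of $P$.} Recall that a piecewise linear embedding of a compact polyhedron is bi-Lipschitz.

\begin{proof}[Proof of Theorem \ref{thm:nash}]
We first prove a version of Proposition \ref{prop:step} in fixed dimension. Let $(F,\theta m)$ be short, with $F\in\cA^N$, and let $f\in\cA$ and $\delta>0$. We claim that arbitrarily close to this pair there is a short pair $(F',\theta'm)$ which $\delta$-resolves $f$, with $F'\in\cA^N$ and $\theta'\ge\theta$.

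By Proposition \ref{prop:step} and Remark \ref{rmk:borel}, there is a pair $(G,\theta_1m)$ with these properties except that $G\in\cA^{N+2}$. Approximate $G$ by a map $\widehat G$ from Lemma \ref{lem:poly}, and put $\theta'=\max\{\theta_1,\|D\widehat G\|^2\}$. As $\widehat G\to G$ we have $\theta'\to\theta_1$ in $L^1(m)$. For a good enough approximation, the short pair $(\widehat G,\theta'm)$ therefore still $\delta$-resolves $f$, by means of some function $\phi$.

The values of $\widehat G$ lie in a compact polyhedron $P\subset\R^{N+2}$ of dimension $k+3$, which we make connected by adding segments. Approximate the coordinate projection $P\to\R^N$ by an embedding $\iota$ as in Minemyer's theorem, and set $F'=\iota\circ\widehat G\in\cA^N$. This map is uniformly close to $F$.

On each simplex, $\iota$ and $\iota^{-1}$ are restrictions of $1$-Lipschitz affine maps between the ambient spaces. Locality thus gives $\|DF'\|\le\|D\widehat G\|$, so $(F',\theta'm)$ is short. Locality also shows that a bounded Lipschitz extension $\phi_1$ of $\phi\circ\iota^{-1}$ satisfies $|D\phi_1|\le(\Lip_a\phi)\circ\iota^{-1}$ a.e. in the space $(\R^N,|\cdot|,F'_\#(\theta'm))$. Hence $\phi_1\circ F'=\phi\circ\widehat G$ and $\Ch(\phi_1)<\cE(f)+\delta$. By \eqref{eq:relax}, $(F',\theta'm)$ $\delta$-resolves $f$. This proves the claim.

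Let $\cD$ be a countable subset of $W\cap C(X)$ as in the proof of Theorem \ref{thm:gen}. Iterate the claim as in that proof, starting from $(0,m)$. We obtain a bounded map $F\colon X\to\R^N$ and a finite measure $\mu=\theta m$, with $\theta\ge1$, such that $(F,\mu)$ $\delta$-resolves every $f\in\cD$ for every $\delta>0$. The bounds $\|DF_n\|^2\le\theta$ pass to the limit, so $F\in\cA^N$ and $\|DF\|^2\le\theta$.

Write $\sigma=F_\#\mu$, and let $\Ch_\sigma$ be the Cheeger energy of $(\R^N,|\cdot|,\sigma)$. The isometry $U\colon L^2(\sigma)\to L^2(\mu)$, $U\phi=\phi\circ F$, has closed range containing $\cD$, so it is onto. For $\phi\in\LIP_b(\R^N)$, \eqref{eq:chain} gives $\cE(U\phi)\le\int(\Lip_a\phi)^2\,\ud\sigma$. As $\mu\ge m$, it follows from \eqref{eq:relax} and lower semicontinuity that
\[
\cE(U\phi)\le\Ch_\sigma(\phi),\qquad\phi\in L^2(\sigma),
\]
where $\cE=\infty$ outside $W$.

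Conversely, $\Ch_\sigma(U^{-1}f)\le\cE(f)$ for $f\in\cD$ by \eqref{eq:relax}, and hence for $f\in W\cap C(X)$. These functions are dense in $W\cap L^2(\mu)$: one first truncates, and then approximates in $W$ and a.e. by uniformly bounded Lipschitz functions. So $W\cap L^2(\mu)$ is the domain of $\cE^\mu$, and the converse inequality holds on all of it.
\end{proof}

\section{Tensor products of separable Sobolev spaces}\label{sec:tensor}

In this section $p\in[1,\infty)$, and $W_X=W^{1,p}(X)$ and $W_Y=W^{1,p}(Y)$ are separable. By the Lusin--Souslin theorem, the injection $W_X\to L^p(X)$ has Borel range and Borel inverse. Hence, for $f\in J^{1,p}(X,Y)$, the map $y\mapsto f^y$ is strongly measurable into $W_X$, and similarly in the other variable. It therefore suffices to prove that the closure $\cT$ of $W_X\otimes W_Y$ in the Banach space
\[
\cJ=L^p(Y;W_X)\cap L^p(X;W_Y)
\]
is all of $\cJ$.

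By truncation and Lipschitz cut-offs, we need only approximate bounded functions $f$ of bounded support. We may then assume that $\mu$ and $\nu$ are probability measures. Indeed, multiply them by bounded integrable weights which are bounded away from zero on bounded sets. This does not change the boundedly supported Sobolev functions or their minimal weak upper gradients, and it preserves separability. Multiplying approximants in the new norm by a fixed product of cut-offs gives approximants in the old one.

Let $\cM$ be the $L^p$-cotangent module of $X$ \cite{Gig}, whose construction is the same for every $p\ge1$. It is a Banach space and an $L^\infty$-module with a pointwise norm. The differential $\ud\colon W_X\to\cM$ is linear and local, satisfies $|\ud u|=|Du|$, and obeys the Leibniz rule for bounded functions. Fix a dense sequence $(u_j)$ in $W_X$. For $\omega\in\cM$ and $g\in L^p(Y;W_X)$ put
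\[
\Delta_n\omega=\inf_{a\in([-1,1]\cap\Q)^n}\Big|\omega-\sum_{j\le n}a_j\,\ud u_j\Big|,\qquad\delta^X_n(g)=\int_Y\|\Delta_n\ud g^y\|_{L^p(X)}^p\,\ud\nu(y),
\]
where the infimum is pointwise. We have $|\Delta_n\omega-\Delta_n\omega'|\le|\omega-\omega'|$, and
\begin{equation}\label{eq:convex}
\Delta_n\Big(\sum_i\psi_i\omega_i\Big)\le\sum_i\psi_i\Delta_n\omega_i
\end{equation}
for finitely many measurable $\psi_i\ge0$ with sum $1$. This is clear for rational simple functions $\psi_i$, and follows in general by continuity. By dominated convergence, $\delta_n^X(g)$ decreases to $0$. We make the same definitions on $Y$, obtaining $\delta_n^Y$.

The next lemma is our substitute for reflexivity.

\begin{lemma}\label{lem:weak}
Suppose that $g_l\in L^p(Y;W_X)$, that $g_l\to g$ in $L^p(X\times Y)$, and that $\lim_n\sup_l\delta_n^X(g_l)=0$. Then $g\in L^p(Y;W_X)$ and $g_l\to g$ weakly in this space.
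\end{lemma}

\begin{proof}
Let $\mathcal K_n\subset L^p(Y;\cM)$ consist of the elements $\sum_{j\le n}a_j\,\ud u_j$ with measurable $a_j\colon X\times Y\to[-1,1]$. The operator $a\mapsto\sum_ja_j\,\ud u_j$ is bounded on the reflexive space $L^{2p}(\sigma)^n$, where $\sigma$ is the finite measure $\big(1+\sum_{j\le n}|Du_j|^p\big)\,\mu\times\nu$. So $\mathcal K_n$ is relatively weakly compact.

We have $\dist(\ud h,\mathcal K_n)^p\le\delta_n^X(h)$ for all $h\in L^p(Y;W_X)$. For simple $h$ this follows by choosing nearly optimal rational coefficients pointwise, and both sides are continuous in $h$. Thus $\{\ud g_l\}$ lies within an arbitrarily small distance of a weakly compact set. By Grothendieck's lemma \cite[Chapter XIII]{Die} it is relatively weakly compact. Since $h\mapsto(h,\ud h)$ embeds $L^p(Y;W_X)$ as a closed subspace of $L^p(X\times Y)\oplus L^p(Y;\cM)$, the sequence $(g_l)$ is relatively weakly compact in $L^p(Y;W_X)$. Its only possible cluster point is $g$.
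\end{proof}

We will smooth $f$ in the $X$-variable by the resolvent of a convex functional adapted to $f$. As in the theory of nonlinear Dirichlet forms \cite{CG}, the lattice identity makes this resolvent order preserving. Its linearizations are then averaging operators, which is what controls the $Y$-derivative.

\begin{proof}[Proof of Theorem \ref{thm:tensor}]
Let $f\in\cJ$ be bounded. Choose $n_1<n_2<\cdots$ with $A:=\sum_k\delta^X_{n_k}(f)<\infty$, and define
\[
\cH(u)=\sum_{k\ge1}\|\Delta_{n_k}\ud u\|_{L^p(X)}^p,\qquad u\in W_X .
\]
Then $\int_Y\cH(f^y)\,\ud\nu=A$ and
\begin{equation}\label{eq:tail}
k\,\|\Delta_{n_k}\ud u\|_{L^p(X)}^p\le\cH(u).
\end{equation}
The functional $\cH$ is convex and lower semicontinuous on $W_X$. Moreover $\cH(0)=0$, $\cH(u+c)=\cH(u)$ for constants $c$, and by locality
\begin{equation}\label{eq:modular}
\cH(u\vee u')+\cH(u\wedge u')=\cH(u)+\cH(u').
\end{equation}
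By \eqref{eq:tail} and Lemma \ref{lem:weak}, with $Y$ a point, $L^p$-convergence within a sublevel set of $\cH$ implies weak convergence in $W_X$.

\emph{Step 1: the resolvent.} Fix $t>0$. For $v\in L^\infty(X)$, let $Rv$ be the minimizer of
\[
\|u-v\|_{L^2(X)}^2+t\,\cH(u),\qquad u\in W_X\cap L^\infty(X).
\]
It exists and is unique. Indeed, by \eqref{eq:modular} a minimizing sequence may be truncated at $\pm\|v\|_\infty$. By the parallelogram law it converges in $L^2$, hence in $L^p$ and weakly in $W_X$.

Clearly $R(v+c)=Rv+c$, and varying the minimizer by constants gives $\int Rv\,\ud\mu=\int v\,\ud\mu$. If $v\le v'$, $u=Rv$ and $u'=Rv'$, then pointwise
\[
(u\wedge u'-v)^2+(u\vee u'-v')^2\le(u-v)^2+(u'-v')^2 .
\]
By \eqref{eq:modular} and uniqueness, $u=u\wedge u'$. Thus $R$ preserves order. Since it commutes with adding constants, it is $1$-Lipschitz in $L^\infty$.

\emph{Step 2: the approximating function.} Let $P_1,\dots,P_N$ be a partition of $X$ into sets of positive measure, and let $F=(F_1,\dots,F_N)$, where
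\[
F_i=\frac1{\mu(P_i)}\int_{P_i}f_x\,\ud\mu(x)\in W_Y\cap L^\infty(Y).
\]
Choose the partition and $\eps\in(0,1)$ so that
\[
e(y):=\Big\|f^y-\sum_iF_i(y)1_{P_i}\Big\|_{L^2(X)}+\eps\quad\text{satisfies}\quad\int_Ye^2\,\ud\nu\le t .
\]
Put $\Phi(s)=R(\sum_is_i1_{P_i})$ for $s\in\R^N$. This map is continuous into $L^\infty$, and $t\cH(\Phi(s))\le\max_is_i^2$. So it is weakly continuous into $W_X$, and hence locally bounded and strongly measurable. Let $\Psi\colon\R^N\to W_X$ be its convolution with a smooth probability density supported in $[-\eps,\eps]^N$. Then $\Psi$ is smooth, and Step 1 gives
\begin{equation}\label{eq:markov}
\partial_i\Psi\ge0,\qquad\sum_i\partial_i\Psi=1,\qquad\int_X\partial_i\Psi\,\ud\mu=\mu(P_i).
\end{equation}
Define $g$ by $g^y=\Psi(F(y))$.

On a cube containing the range of $F$, approximate $\Psi$ in $C^1$ by polynomials $\Psi_l$ with coefficients in $W_X$, for instance Bernstein polynomials. The functions $\Psi_l\circ F$ belong to $W_X\otimes W_Y$ and converge to $g$ in $L^p(Y;W_X)$. Their $Y$-differentials are $\sum_i\partial_i\Psi_l(F)\,\ud F_i$, and
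\[
\int_Y\int_X|\partial_i(\Psi_l-\Psi)(F(y))|^p\,\ud\mu\;|\ud F_i|^p(y)\,\ud\nu(y)\le\|\Psi_l-\Psi\|_{C^1}^p\|F_i\|_{W_Y}^p\to0 .
\]
Thus they also converge in $L^p(X;W_Y)$. We conclude that $g\in\cT$ and
\begin{equation}\label{eq:dg}
\ud g_x=\sum_i\psi_i(x,\cdot)\,\ud F_i,\qquad\text{where }\psi_i(\cdot,y)=\partial_i\Psi(F(y)).
\end{equation}

\emph{Step 3: estimates.} By \eqref{eq:convex}, \eqref{eq:markov}, \eqref{eq:dg} and two applications of Jensen's inequality,
\begin{equation}\label{eq:Y}
\delta_n^Y(g)\le\sum_i\int_Y\int_X\psi_i\,\ud\mu\,(\Delta_n\ud F_i)^p\,\ud\nu=\sum_i\mu(P_i)\|\Delta_n\ud F_i\|_{L^p(Y)}^p\le\delta_n^Y(f).
\end{equation}
Next let $v=\sum_i(F_i(y)-s_i)1_{P_i}$ with $s\in[-\eps,\eps]^N$. Using $f^y$ as a competitor for $Rv$, we get $\|Rv-v\|_{L^2}^2+t\cH(Rv)\le e(y)^2+t\cH(f^y)$. Therefore
\[
\cH(Rv)\le\cH(f^y)+e(y)^2/t,\qquad\|Rv-f^y\|_{L^2}^2\le4e(y)^2+2t\cH(f^y).
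\]
By convexity the same bounds hold for the average $g^y$ of the functions $Rv$. Integrating in $y$ and using \eqref{eq:tail},
\begin{equation}\label{eq:X}
\delta_{n_k}^X(g)\le\frac{A+1}k,\qquad\|g-f\|_{L^2(X\times Y)}^2\le(4+2A)t .
\end{equation}

Finally, let $t\to0$ along a sequence. The resulting functions $g_l\in\cT$ are bounded by $\|f\|_\infty+1$, so by \eqref{eq:X} they converge to $f$ in $L^p$. By \eqref{eq:Y}, \eqref{eq:X} and Lemma \ref{lem:weak}, applied in each variable, they converge weakly in both Bochner spaces and hence in $\cJ$. The closed subspace $\cT$ is weakly closed, so $f\in\cT$.
\end{proof}

\begin{remark}\label{rmk:nonsep}
Let $X=\prod_i[0,2^{-i}]\subset\ell^1$, and let $Y=\{-1,1\}^\N$ with any compatible metric, both equipped with the product of the uniform probability measures. Then $W^{1,p}(Y)=L^p(Y)$ is separable. The function $f(x,y)=\sum_ix_iy_i$ is $1$-Lipschitz in $x$ and belongs to $J^{1,p}(X,Y)$. Considering segments parallel to a coordinate axis shows that $|D(f^y-f^{y'})|=2$ a.e. whenever $y\ne y'$. Hence $y\mapsto f^y$ is not essentially separably valued in $W^{1,p}(X)$, and $f$ is not a limit of elements of the algebraic tensor product.
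\end{remark}

\end{document}
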